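\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathfrak X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\T}{\mathcal T}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\title{Reconstruction of closed real-analytic manifolds\\ from their groups of analytic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
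The classical proofs that a manifold is determined by its group of homeomorphisms, or of $C^k$ diffeomorphisms, rest on elements with small support. A group of real-analytic diffeomorphisms has no such elements. We prove a reconstruction theorem for these groups.

\smallskip
{\bf Theorem 1 } Let $M$ and $N$ be closed connected real-analytic manifolds which are not both exotic $4$-spheres. Every group isomorphism from $\Diff^\omega(M)$ onto $\Diff^\omega(N)$ is conjugation by a real-analytic diffeomorphism from $M$ to $N$. The same holds for the identity components.

See Theorem \ref{main}.

\smallskip
{\bf Theorem 2 } If $M$ is a closed connected real-analytic manifold which is not an exotic $4$-sphere, then every automorphism of $\Diff^\omega(M)$ is inner.

See Corollary \ref{inner}.

\smallskip
No continuity is assumed. The proof recovers the Borel structure of the group from the solvability of equations in it.
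\end{abstract}

\section{Introduction}

\subsection*{Plan of the introduction.}
Section \ref{s11} recalls the reconstruction problem and states the results. Section \ref{s12} summarizes the proof. Section \ref{s13} lists what remains open, and Section \ref{s14} describes earlier work and the ideas taken from it.

\subsection{General description.}\label{s11}

We use the terminology of Rubin and Yomdin \cite{RY}.

\begin{defn}
Let $H$ and $H'$ be groups of homeomorphisms of spaces $X$ and $X'$. A homeomorphism $\tau:X\to X'$ {\it induces} an isomorphism $\varphi:H\to H'$ if $\varphi(g)=\tau g\tau^{-1}$ for all $g\in H$. A category of spaces and invertible maps is {\it determining} if every isomorphism between the automorphism groups of two objects is induced by a morphism.
\end{defn}

\begin{examples}
The following categories are known to be determining.

(a) Topological manifolds, by Whittaker \cite{W}. Rubin \cite{Ru} extended this to wide classes of spaces and groups.

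(b) $C^k$ manifolds for $1\le k\le\infty$, by Takens \cite{Ta} and Filipkiewicz \cite{Fi}. See \cite{Ba,Ry} for manifolds with geometric structures.

(c) Euclidean domains with quasiconformal maps, by Gol'dshtein and Rubin \cite{GR}.

(d) Open subsets of normed spaces with locally bilipschitz or locally bi-H\"older maps, by Rubin and Yomdin \cite{RY}.
\end{examples}

In each of these cases one first recognizes algebraically the elements supported in a small open set, and then recovers the points. This cannot be done in the real-analytic category. An analytic diffeomorphism of a connected manifold which is the identity on an open set is the identity everywhere. We show that the group determines the manifold all the same.

\medskip\noindent{\bf Terminology }
``Analytic'' means real-analytic. The manifolds $M$ and $N$ are closed, connected, analytic and of positive dimension. $\Diff^\omega(M)$ is the group of analytic diffeomorphisms of $M$, and $\Diff^\omega_0(M)$ consists of those which are smoothly isotopic to the identity. A group $H$ is {\it admissible} for $M$ if $\Diff_0^\omega(M)\le H\le\Diff^\omega(M)$. An {\it exotic $4$-sphere} is a manifold which is homotopy equivalent but not diffeomorphic to $S^4$.

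\begin{theorem}\label{main}
Suppose that $M$ and $N$ are not both exotic $4$-spheres. Let $H$ and $H'$ be admissible for $M$ and $N$, and let $\varphi:H\to H'$ be an isomorphism of abstract groups. Then $\varphi$ is induced by a unique analytic diffeomorphism $\tau:M\to N$.
\end{theorem}

So closed connected analytic manifolds, with the possible counterexamples to the smooth $4$-dimensional Poincar\'e conjecture left out, form a determining category.

\begin{cor}\label{inner}
{\rm(a)} If $M$ is not an exotic $4$-sphere, then every automorphism of $\Diff^\omega(M)$ is inner, and $\mathrm{Aut}(\Diff_0^\omega(M))=\Diff^\omega(M)$.

{\rm(b)} Any two manifolds with isomorphic admissible groups are homeomorphic.
\end{cor}

\subsection{Equations, fixed points and test sets.}\label{s12}

The proof uses one subset $\T$ of $H$, called a {\it test set}. It is defined by the solvability of equations in $H$, it is a neighborhood of one of its points, and it is not dense. In Section \ref{s3} we show that if $H$ has a test set, then every isomorphism from $H$ onto an admissible group is Borel, and hence is induced by an analytic diffeomorphism.

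Here is the source of test sets. Suppose that $Z_1,Z_2\subseteq M$ cannot be moved apart. Let the $a_i$'s fix $Z_1$ pointwise and the $b_i$'s fix $Z_2$ pointwise. For any $u$ and $v$, the diffeomorphism
\begin{equation}\label{model}
f=u\,a_0\,(vb_1v^{-1})\,a_1\cdots(vb_rv^{-1})\,a_r\,u^{-1}
\end{equation}
fixes the points of $u(Z_1\cap v(Z_2))$. Thus the topology of $M$ can force every $f$ for which (\ref{model}) is solvable to have many fixed points. Such $f$'s are not dense.

The main difficulty is to solve (\ref{model}) for all $f$ near a given one, with {\it analytic} $u$ and $v$. Composition with the constants shrinks the complex domain of the unknowns by a definite factor, so Newton's method does not apply directly. Section \ref{s2} contains a solvability theorem for a general word. Its main hypothesis is that at each point of $M$, some occurrence of an unknown is carried to all the other occurrences of that unknown by expanding maps.

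In Section \ref{s4} we construct a suitable word on every manifold which is not a homotopy sphere. On homotopy spheres we use periodic diffeomorphisms in place of intersections. This is done in Section \ref{s5}, where the proof is concluded.

\subsection{Further questions.}\label{s13}

\begin{question}
Does Theorem \ref{main} hold when $M$ and $N$ are both exotic $4$-spheres? Our proof does not cover this case. By Proposition \ref{symm}, it would suffice to find in $\Diff_0^\omega(M)$ a nontrivial element of finite order with infinitely many fixed points.
\end{question}

\begin{question}
Does Theorem \ref{main} hold for noncompact manifolds?
\end{question}

\subsection{Related work.}\label{s14}

Recent extensions of the theorems of Whittaker and Filipkiewicz deal with homomorphisms (Chen and Mann \cite{CM}), with finitely generated groups (Mann and Wolff \cite{MW}) and with elementary equivalence (Kim, Koberda and de la Nuez Gonz\'alez \cite{KKN}). They concern regularity at most $C^\infty$. The normal subgroups and the abelianization of $\Diff_0^\omega(M)$ were studied by Herman \cite{He} for tori and by Tsuboi \cite{Ts} for certain manifolds with a circle action. We know of no earlier reconstruction theorem for the analytic diffeomorphism groups of general closed manifolds.

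The Lie algebra version of Theorem \ref{main} is due to Grabowski \cite{Gr}, and it is used in the last step of our proof. Proving that an isomorphism is Borel by means of algebraically defined sets is the method of Kallman \cite{Ka}, whose sets come from small supports. Gaining regularity by conjugating with an expansion goes back to Mather \cite{Ma}. The combination of a $\bar\partial$-problem with a rapidly convergent iteration is modeled on Forstneri\v c's splitting lemma \cite{Fo}. The cup product argument in Section \ref{s4} is that of Lusternik and Schnirelmann.

\section{Solving equations in analytic diffeomorphisms}\label{s2}

\subsection{Tubes.}

Fix $M$, and let $n=\dim M$ and $G=\Diff_0^\omega(M)$. Let $\X=\X(M)$ be the Lie algebra of analytic vector fields. By \cite{Mo} we may regard $M$ as an analytic submanifold of some $\R^d$, and we give it the induced metric. Smooth maps and vector fields can then be $C^\infty$ approximated by analytic ones. In particular, $G$ is dense in $\Diff_0^\infty(M)$, and diffeomorphic manifolds are analytically diffeomorphic. A diffeomorphism $g$ {\it expands at} $p$ if $|Dg(p)\xi|>|\xi|$ for all nonzero $\xi\in T_pM$.

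Let $M^\C\subseteq\C^d$ be a small complexification of $M$, and let $\varpi$ be the holomorphic extension of the nearest point retraction onto $M$. For $z\in M^\C$, the map $\Pi(z)=D\varpi(z)$ is a projection of $\C^d$ onto $T_zM^\C$. A map or a vector field is {\it real} if it commutes with complex conjugation. The {\it real part} of a field $Y$ is $\frac12(Y(z)+\overline{Y(\bar z)})$.

Smooth functions on $M$ are extended to $M^\C$ by composing with $x(z)=\varpi(\operatorname{Re}z)$. For a smooth function $\gamma>0$ on $M$ define
\[
D_\gamma(t)=\{z\in M^\C:\ |\im z|<t\gamma(z)\},\qquad D(t)=D_1(t).
\]
The function $\Psi_\gamma=|\im z|^2/\gamma^2$ is strictly plurisubharmonic near $M$, since at points of $M$ its Levi form is a positive multiple of that of $|\im z|^2$. Hence there is $t_0$ such that the tubes $D(t)$, $t\le t_0$, are connected, relatively compact, smoothly bounded and Stein, and each is Runge in the larger ones \cite[\S5.2]{Ho}. They form a neighborhood base of $M$.

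Let $\X(t)\subseteq\X$ be the space of real holomorphic vector fields on $D(t)$, with the topology of locally uniform convergence. If $t<\rho\le t_0$, then $\X(\rho)$ is dense in $\X(t)$. Indeed, one approximates the components, applies $\Pi$ and takes the real part.

Taylor's formula in a holomorphic chart shows that for $g\in\Diff^\omega(M)$, $z$ near $M$ and $x=x(z)$,
\begin{equation}\label{taylor}
x(g(z))=g(x)+O(|\im z|^2),\quad \im g(z)=Dg(x)\Pi(x)\im z+O(|\im z|^2).
\end{equation}

We say that $g_\nu\to g$ {\it analytically} if all these maps extend holomorphically to one tube and converge uniformly on it. The group operations respect analytic convergence. A set is an {\it $\omega$-neighborhood} of $g$ if every sequence which converges analytically to $g$ is eventually in it.

\subsection{Statement of the solvability theorem.}

\begin{defn}\label{word}
(a) A {\it word} is a formal product $w=y_1\cdots y_L$ with factors of two kinds.

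A factor of the {\it first kind} is $y_l=c_l\,x_{j(l)}^{\kappa_l}\,c_l^{-1}$, where $c_l\in G$ is a constant, $\kappa_l=\pm1$, and the $x_j$'s are unknowns. A finite group $Q_j\le G$, possibly trivial, is attached to each unknown, and $x_j$ ranges over the centralizer of $Q_j$ in $G$.

A factor $y_l$ of the {\it second kind} is given by a set $\fa_l\subseteq\X$. It ranges, independently of the other factors, over the group generated by the flows of the members of $\fa_l$.

The set of values of $w$ is denoted by $\mathrm{Val}(w)$.

(b) The {\it rivals} of a factor $y_l$ of the first kind are the maps $c_{l'}\,q\,c_l^{-1}$, one for each pair $(l',q)\ne(l,\Id)$ with $j(l')=j(l)$ and $q\in Q_{j(l)}$. The word is {\it expanding} if for every $p\in M$ there is a factor of the first kind all of whose rivals expand at $p$.

(c) A {\it $\rho$-variation} of $w$ is either a member of some $\fa_l\cap\X(\rho)$, or a sum $\sum_{j(l)=j}\kappa_l\,c_{l*}\alpha$, where $j$ is fixed, $\alpha\in\X$ is $Q_j$-invariant, and all the summands belong to $\X(\rho)$. The word is {\it spanning} if for some $\rho\le t_0$ its $\rho$-variations span a dense subspace of $\X(\rho)$.
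\end{defn}

The space $\X(\rho)$ is separable and metrizable. So a spanning word remains spanning when the $\fa_l$'s are replaced by suitable countable subsets.

\begin{theorem}\label{solve}
If $w$ is expanding and spanning, then $\mathrm{Val}(w)$ is an $\omega$-neighborhood of $\Id$.
\end{theorem}

\subsection{Cutting off a holomorphic vector field.}

On a thin tube, multiplication by a smooth cutoff function almost preserves holomorphy. Let $\|\cdot\|_t$ denote the $L^2$ norm on $D(t)$ for the metric induced from $\C^d$. A map $\psi\in G$ is {\it $(t,\eta)$-small} if it extends holomorphically to a neighborhood of the closure of $D(t)$ and $\|\psi-\Id\|_{C^2(D(t))}\le\eta$.

\begin{lemma}\label{cut}
Let $1<\lambda\le2$. Let $\chi$ and $\gamma\ge1$ be smooth real functions on $M$, with $\gamma=1$ near $\operatorname{supp}\chi$. There is $C_0$ such that for every sufficiently small $\eps>0$ there is $\eta>0$ with the following property.

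Let $t\in[\eps,\lambda\eps]$, let $\psi$ be $(t,\eta)$-small, and let $E\in\X(t)$ satisfy $\|E\|_t\le1$. Then there is $\beta\in\X$ such that

{\rm(1)} $\beta$ extends holomorphically to $D_\gamma(\eps/\lambda)$, with $L^2$ norm at most $C_0$;

{\rm(2)} $\psi^*\beta\in\X(t)$ and $\|\psi^*\beta-\chi E\|_t\le C_0\eps$.
\end{lemma}

\begin{proof}
In this proof $c$ and $C$ denote positive constants independent of $\eps$.

Extend $\psi-\Id$ smoothly beyond the closure of $D(t)$, cut it off, add $\Id$ and apply $\varpi$. This gives a smooth extension $\tilde\psi:D(t_0)\to D(t_0)$ of $\psi|D(t)$, equal to $\Id$ off a compact set. For fixed $\eps$, its $C^2$ distance from $\Id$ is $O(\eta)$, uniformly in $t$. So for small $\eta$ it is a diffeomorphism, and $\Psi_\gamma\circ\tilde\psi^{-1}$ is strictly plurisubharmonic near the closure of
\[
\Omega=\tilde\psi(D_\gamma(t))=\{\Psi_\gamma\circ\tilde\psi^{-1}<t^2\}.
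\]
Thus $\Omega$ is Stein. Also, $\psi(D(t))\cup D_\gamma(\eps/\lambda)\subseteq\Omega\subseteq D(C\eps)$.

The part of $D_\gamma(t)$ lying over $\operatorname{supp}\chi$ is contained in $D(t)$. Therefore $U=\psi_*(\chi E)$, extended by zero, is a smooth field on $\Omega$. We have $\bar\partial U=\bar\partial(\chi\circ\psi^{-1})\,\psi_*E$. So the $L^2$ norms of $U$ and $\bar\partial U$ are at most $C$.

We use H\"ormander's estimate in the following form \cite[VIII, \S6]{De}. Let $(\Omega,\omega)$ be a Stein K\"ahler manifold, and suppose that $i\partial\bar\partial\phi+\mathrm{Ric}(\omega)\ge a\omega$ with $a>0$. Then every $\bar\partial$-closed $(0,1)$-form $\theta$ in $L^2(e^{-\phi})$ equals $\bar\partial\zeta$ for some $\zeta$ with $\int|\zeta|^2e^{-\phi}\le C_na^{-1}\int|\theta|^2e^{-\phi}$.

Take $\phi=|\im z|^2/\eps^2$. Then $0\le\phi\le C$ on $\Omega$, and for small $\eps$ we may take $a=c\eps^{-2}$. We obtain $\zeta:\Omega\to\C^d$ with $\bar\partial\zeta=\bar\partial U$ and $\|\zeta\|_{L^2(\Omega)}\le C\eps$. The field $\Pi(U-\zeta)=U-\Pi\zeta$ is holomorphic on $\Omega$. The set $\psi(D(t))\cup D_\gamma(\eps/\lambda)$ is invariant under conjugation, and $U$ is real on it. The real part $\beta$ of $U-\Pi\zeta$ on this set satisfies (1) and (2).
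\end{proof}

\subsection{Proof of Theorem \ref{solve}.}

{\bf Part 1. The choice of constants.}
Since $w$ is expanding, there are an open cover $U_1,\dots,U_r$ of $M$, factors $y_{l_1},\dots,y_{l_r}$ and $\lambda\in(1,2]$ such that $|Dg(x)\xi|\ge\lambda^5|\xi|$ for every $x\in U_i$ and every rival $g$ of $y_{l_i}$. Let $\{\chi_i\}$ be a smooth partition of unity with $\operatorname{supp}\chi_i\subseteq U_i$. Choose smooth $\gamma_i\ge1$, equal to $1$ near $\operatorname{supp}\chi_i$, and so large off $U_i$ that
\[
\gamma_i(x)\,|Dg(x)\xi|\ge\lambda^5|\xi|
\]
for all $x\in M$, $\xi\in T_xM$ and all rivals $g$ of $y_{l_i}$. By (\ref{taylor}), for small $\eps$ these rivals satisfy
\begin{equation}\label{gain}
g^{-1}(D(\lambda^2\eps))\subseteq D_{\gamma_i}(\eps/\lambda^2).
\end{equation}

Let $C_0$ serve in Lemma \ref{cut} for all the pairs $(\chi_i,\gamma_i)$, and let $\rho$ be as in Definition \ref{word}(c). Fix any $\eps$ so small that (\ref{gain}) and Lemma \ref{cut} hold, $rC_0\eps\le1/8$ and $\lambda^2\eps<\rho$. It suffices to show that every $f\in G$ which is uniformly close enough to $\Id$ on $D(\lambda^2\eps)$ belongs to $\mathrm{Val}(w)$. From now on constants may depend on $\eps$.

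Suppose that each $\beta_i\in\X$ is holomorphic on $D_{\gamma_i}(\eps/\lambda)$, with $L^2$ norm at most $C_0$. Then $\beta_i$ is uniformly bounded on $D_{\gamma_i}(\eps/\lambda^2)$. So by (\ref{gain}) there is $C_1$ such that every sum
\begin{equation}\label{rest}
R=\sum_i\ \sum_{g\text{ rival of }y_{l_i}}\pm\, g_*\beta_i,
\end{equation}
and each of its terms, belongs to $\mathcal B=\{R\in\X(\lambda^2\eps):\sup|R|\le C_1\}$. By Montel's theorem, $\mathcal B$ is precompact for $\|\cdot\|_{\lambda\eps}$. The $\rho$-variations span a dense subspace of $\X(\lambda^2\eps)$. Hence there is a finite set $\mathcal F$ of linear combinations of $\rho$-variations such that every member of $\mathcal B$ is within $1/8$ of a member of $\mathcal F$ in the norm $\|\cdot\|_{\lambda\eps}$.

Only finitely many nonzero members of the $\fa_l$'s occur in $\mathcal F$. Replace each factor of the second kind by a product of factors $\exp(sX)$, one for each of these members $X$ of its $\fa_l$, and each with its own real unknown $s$. Renumber the factors as $y_1,\dots,y_S$. We shall solve $y_1\cdots y_S=f$.

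\medskip{\bf Part 2. The linearized equation.}
Given values of the unknowns, put $\psi_l=y_l\cdots y_S$ and $\psi_{S+1}=\Id$. A {\it correction} is a tuple $V=(V_1,\dots,V_S)$ of the following form. For factors of the first kind, $V_l=\kappa_lc_{l*}\alpha_{j(l)}$, where each $\alpha_j\in\X$ is $Q_j$-invariant. For a factor $\exp(s_lX)$, $V_l=\sigma_lX$ with $\sigma_l\in\R$. Corrections form a vector space. To {\it apply} $V$ is to replace $x_j$ by $\exp(\alpha_j)x_j$ and $s_l$ by $s_l+\sigma_l$.

This changes $y_l$ to $y_l\exp V_l$ if $\kappa_l=-1$, and to $(\exp V_l)y_l$ in all other cases. Put $\hat\psi_l=\psi_{l+1}$ in the former case and $\hat\psi_l=\psi_l$ in the latter, and let $Y_l=\hat\psi_l^*V_l$. By downward induction on $l$, the new partial products are
\begin{equation}\label{update}
\psi_l'=\psi_l\circ\exp Y_l\circ\dots\circ\exp Y_S .
\end{equation}

{\bf Claim.} There are $\eta>0$ and $C_2$ such that the following holds. Let $t\in[\eps,\lambda\eps]$, let all $\psi_l$ be $(t,\eta)$-small, and let $E\in\X(t)$ with $\|E\|_t<\infty$. Then there is a correction such that $Y_l\in\X(t)$, $\sum_lY_l=E$ and $\sum_l\|Y_l\|_t\le C_2\|E\|_t$.

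{\bf Proof } We may assume that $\|E\|_t=1$. Let $\beta_i$ be given by Lemma \ref{cut} for $\chi_i$, $\gamma_i$, $\hat\psi_{l_i}$ and $E$. Let $V^i$ be the correction in which only the unknown with index $j=j(l_i)$ is varied, with
\[
\alpha_j=\kappa_{l_i}\sum_{q\in Q_j}q_*\,c_{l_i}^*\beta_i .
\]
For $j(l)=j$ its entries are $V^i_l=\kappa_l\kappa_{l_i}\sum_q(c_lqc_{l_i}^{-1})_*\beta_i$. The term with $(l,q)=(l_i,\Id)$ is $\beta_i$. Its contribution to $\sum Y_l$ is within $C_0\eps$ of $\chi_iE$. Every other term is $\pm g_*\beta_i$ for a rival $g$, and belongs to $\mathcal B$. By the Cauchy estimates, pulling it back by $\hat\psi_l$ changes it on $D(t)$ by $O(\eta)$. So for the correction $\sum_iV^i$,
\[
\Big\|\sum_lY_l-E-R\Big\|_t\le\tfrac18+O(\eta),
\]
where $R\in\mathcal B$ is a sum of the form (\ref{rest}).

Choose a member of $\mathcal F$ within $1/8$ of $R$. It is the sum of the entries of a correction $V^0$, taken from a fixed finite list, all of whose entries lie in $\X(\rho)$. Pulling these entries back again changes them by $O(\eta)$. Thus for small $\eta$, the correction $\sum_{i\ge1}V^i-V^0$ satisfies
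\[
\Big\|\sum_lY_l-E\Big\|_t\le\tfrac14+O(\eta)\le\tfrac12,
\]
and $\sum_l\|Y_l\|_t$ is bounded by a constant.

Repeat the construction with $E-\sum_lY_l$ in place of $E$, and so on, keeping the $\psi_l$'s fixed. The resulting series of $Y_l$'s converge geometrically in $\|\cdot\|_t$, hence in $\X(t)$. The linear relations which define a correction pass to the limit. The Claim is proved.

\medskip{\bf Part 3. The iteration.}
Let $\delta_\nu=(\lambda-1)\eps2^{-\nu-1}$, $t^{(0)}=\lambda\eps$ and $t^{(\nu+1)}=t^{(\nu)}-\delta_\nu$. So $t^{(\nu)}$ decreases to $\eps$. We start with $x_j=\Id$ and $s_l=0$.

At stage $\nu$, suppose that all $\psi_l$ are $(t^{(\nu)},\eta)$-small, and that $h=\psi_1^{-1}f$ extends holomorphically to $D(t^{(\nu)})$ with $|h-\Id|\le\mu_\nu$. Write $t,\delta,\mu$ for $t^{(\nu)},\delta_\nu,\mu_\nu$. Put $E(z)=\Pi(z)(h(z)-z)$. Since $h=\varpi\circ h$, we have $h(z)=z+E(z)+O(\mu^2)$. Apply the correction given by the Claim.

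By the Cauchy estimates, $|Y_l|+|DY_l|\le C\delta^{-n-1}\mu$ on $D(t-\delta/4)$. Suppose that this bound is small compared with $\delta$. Then (\ref{update}) and
\[
h'=(\psi_1')^{-1}f=\exp(-Y_S)\circ\dots\circ\exp(-Y_1)\circ h
\]
define holomorphic maps on $D(t-\delta/2)$. There,
\[
h'(z)=z+E(z)-\sum_lY_l(z)+O(\delta^{-2n-2}\mu^2)=z+O(\delta^{-2n-2}\mu^2),
\]
and $|\psi_l'-\psi_l|\le C\delta^{-n-1}\mu$. Hence, with $C$ independent of $\nu$, we may take
\[
\mu_{\nu+1}=C\delta_\nu^{-2n-2}\mu_\nu^2,\qquad\text{and}\qquad
\|\psi_l'-\psi_l\|_{C^2(D(t^{(\nu+1)}))}\le C\delta_\nu^{-n-3}\mu_\nu .
\]
If $\mu_0$ is small enough, then by induction $\mu_\nu\le2^{-(2n+4)\nu}\mu_0$. Then the smallness assumption holds at every stage, and the $C^2$ increments add up to less than $\eta$.

So the $\psi_l$'s converge uniformly on $D(\eps)$ to members of $G$, and $\psi_1\to f$. The factors $y_l=\psi_l\psi_{l+1}^{-1}$ converge too. Hence each $x_j$ converges to a member of $G$ which commutes with $Q_j$. Each $s_l$ converges, since its increment at stage $\nu$ is $O(\mu_\nu)$. Thus $f\in\mathrm{Val}(w)$. \qed

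\section{Obtaining an analytic diffeomorphism from a test set}\label{s3}

\subsection{Existential sets.}

Let $H$ be admissible for $M$. Unless stated otherwise, $H$ carries the $C^\infty$ topology inherited from the Polish group $\Diff^\infty(M)$. Let $K_j$ be the set of all $g\in H$ such that $g$ and $g^{-1}$ extend to holomorphic maps $D(t_0/j)\to\C^d$ bounded by $j$. Then $H=\bigcup_jK_j$. By the theorems of Montel and Vitali, $K_j$ is compact, and a convergent sequence in $K_j$ converges analytically. In particular, $H$ is a standard Borel space.

\begin{defn}
(a) The {\it existential} subsets of the powers of $H$ are those obtained from solution sets of group equations with constants in $H$, by countable unions, countable intersections and projections.

(b) A {\it test set} is an existential set $\T\subseteq H$ which is an $\omega$-neighborhood of some $f_0\in G$, and whose closure does not contain $G$.
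\end{defn}

Existential sets are Souslin sets, and group isomorphisms take existential sets to existential sets. The next lemma provides existential sets which contain a given flow and have prescribed fixed points.

For $X\in\X$, let $\Delta(X)$ be the set of all $g\in H$ such that for every $r\ge1$, $g$ is the $r$-th power of a member of $H$ which commutes with $\exp(sX)$ for all rational $s$. This set is existential and contains the flow of $X$. A zero $z$ of $X$ is {\it marked} if it is isolated among the zeros $z'$ for which $DX(z')$ and $DX(z)$ have the same characteristic polynomial. For example, an isolated zero is marked.

\begin{lemma}\label{marked}
Every member of $\Delta(X)$ fixes every marked zero of $X$.
\end{lemma}

\begin{proof}
The zeros with a given characteristic polynomial form a compact analytic set. It has finitely many components, and so finitely many isolated points, say $k$. A diffeomorphism which commutes with the flow of $X$ permutes these points. So its $k!$-th power fixes them.
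\end{proof}

\subsection{The criterion.}

\begin{theorem}\label{criterion}
Let $H$ and $H'$ be admissible for $M$ and $N$, and suppose that $H$ has a test set. Then every isomorphism $\varphi:H\to H'$ is induced by a unique analytic diffeomorphism.
\end{theorem}

\begin{proof}
Let $\T$ and $f_0$ be as in the definition. For distinct points $p,p'$ there is an analytic field which vanishes at $p$ and not at $p'$. Therefore:
\begin{itemize}
\item[$(*)$] A diffeomorphism which preserves every analytic vector field is the identity.
\end{itemize}

{\bf Claim 1.} For distinct $g,g'\in H$ there is an existential $\omega$-neighborhood of $g$ whose closure does not contain $g'$.

{\bf Proof } Let $k=g^{-1}g'$. By $(*)$, some commutator $[k,\exp X]$ is nontrivial. So the normal closure of $k$ in $H$ meets $G$ in a nontrivial normal subgroup of $G$. Since $G$ is dense in $\Diff_0^\infty(M)$, the closure of this subgroup is normal in $\Diff_0^\infty(M)$. That group is simple \cite{Th,Ba}, so the subgroup is dense in it. Hence there is a product $\pi(x)$ of conjugates of $x^{\pm1}$ such that $\pi(k)f_0$ lies outside the closure of $\T$. Since $\pi(\Id)=\Id$, the set $\{x\in H:\pi(g^{-1}x)f_0\in\T\}$ is as required.

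\smallskip{\bf Claim 2.} $\varphi$ and $\varphi^{-1}$ are Borel.

{\bf Proof } Fix $j$. An $\omega$-neighborhood of $g\in K_j$ contains a relative neighborhood of $g$ in $K_j$. By Claim 1 and the Lindel\"of property, there are relatively open sets $O_\nu,O'_\nu\subseteq K_j$ and existential sets $\T_\nu$, $\nu\in\mathbb N$, such that $O_\nu\subseteq\T_\nu$, $O_\nu'\cap\T_\nu=\emptyset$, and the sets $O_\nu\times O'_\nu$ cover all pairs of distinct points of $K_j$. The same argument, with $g'$ ranging over the whole of $H$, allows us to take $O'_\nu$ open in $H$ and to cover all pairs $(g,g')\in K_j\times H$ with $g\ne g'$. Then for $g\in K_j$ and $h\in H'$,
\[
h=\varphi(g)\quad\Longleftrightarrow\quad\text{for all }\nu,\ \ g\notin O_\nu\ \text{ or }\ h\in\varphi(\T_\nu).
\]
The sets $\varphi(\T_\nu)$ are existential in $H'$. So the graph of $\varphi$ is a Souslin set, and the Claim follows from \cite[14.12]{Ke}.

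\smallskip The next two claims use only Claim 2. So they hold for $\varphi^{-1}$ as well.

\smallskip{\bf Claim 3.} If $f_\nu\to f$ analytically in $H$, then $\varphi(f_\nu)\to\varphi(f)$ in the $C^\infty$ topology.

{\bf Proof } We may assume that $f=\Id$, that $f_\nu\in G$, and that $f_\nu^{\pm1}\to\Id$ uniformly on $D(3t)$. Let $\mathcal P$ be the set of all $g\in G$ which extend to a continuous map from the closure of $D(t)$ into $D(2t)$, holomorphic on $D(t)$. With the uniform metric, $\mathcal P$ is a nonempty open subset of a complete separable space. So it is Polish. Its inclusion in $H$ is continuous. By Claim 2 and \cite[8.38]{Ke}, there is a comeager $\mathcal R\subseteq\mathcal P$ such that $\varphi|\mathcal R$ is continuous.

Left multiplication by $f_\nu$ is a homeomorphism between the open sets $\mathcal P\cap f_\nu^{-1}\mathcal P$ and $\mathcal P\cap f_\nu\mathcal P$. For each $g\in\mathcal P$, the sequence $f_\nu g$ is eventually in $\mathcal P$ and converges there to $g$. By Baire's theorem there is $g\in\mathcal R$ such that $f_\nu g\in\mathcal R$ for all large $\nu$. Hence $\varphi(f_\nu)=\varphi(f_\nu g)\varphi(g)^{-1}\to\Id$.

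\smallskip{\bf Claim 4.} For every $X\in\X(M)$ there is $X'\in\X(N)$ such that $\varphi(\exp sX)=\exp sX'$ for all $s$.

{\bf Proof } By Claim 3, $h_s=\varphi(\exp sX)$ depends continuously on $s$. By Baire's theorem, one of the compact sets $K_j$ of $H'$ contains $h_s$ for all $s$ in some interval. Composing on the right with a fixed $h_{s_0}$, we see that for $|s|\le\delta$ the maps $h_s$ extend holomorphically to one tube, with one bound.

Regard the $h_s$'s as maps into the Euclidean space containing $N$. Then $F=\delta^{-1}\int_0^\delta h_s\,ds$ is analytic, and it is an embedding if $\delta$ is small. Now $F\circ h_\sigma=\delta^{-1}\int_\sigma^{\sigma+\delta}h_s\,ds$ is differentiable in $\sigma$. So $h_s$ is the flow of the field $X'$ determined by $DF\cdot X'=(h_\delta-\Id)/\delta$. This field is analytic.

\smallskip
The map $X\mapsto X'$ is a bijection from $\X(M)$ to $\X(N)$, and it commutes with multiplication by scalars. Consider the product formulas
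\[
\big(\exp\tfrac X\nu\,\exp\tfrac Y\nu\big)^\nu\to\exp(X+Y),\qquad
\big[\exp\tfrac X\nu,\exp\tfrac Y\nu\big]^{\nu^2}\to\exp(-[X,Y]).
\]
They hold for the holomorphic extensions of $X$ and $Y$, uniformly on a small tube. So the convergence is analytic. Apply Claim 3 to these sequences, with $X$ and $Y$ replaced by arbitrary multiples, and compare with the same formulas on $N$. It follows that $X\mapsto X'$ is an isomorphism of Lie algebras.

By Grabowski's theorem \cite{Gr}, every isomorphism between the Lie algebras of all analytic vector fields on two analytic manifolds is induced by an analytic diffeomorphism. So $X'=\tau_*X$ for some analytic diffeomorphism $\tau:M\to N$. For $g\in H$ we have $(g_*X)'=\varphi(g)_*X'$, that is, $(\tau g)_*X=(\varphi(g)\tau)_*X$ for every $X$. By $(*)$, $\varphi(g)=\tau g\tau^{-1}$. The uniqueness of $\tau$ also follows from $(*)$.
\end{proof}

\section{Manifolds which are not homotopy spheres}\label{s4}

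\subsection{General description.}

Let $m=m(M)$ be the least number of critical points of a Morse function on $M$. The time-one map of the gradient flow of such a function has exactly $m$ fixed points, all nondegenerate. The same is true of nearby diffeomorphisms. Hence, for any $M$:
\begin{itemize}
\item[$(**)$] If every member of $\T$ has more than $m$ fixed points, then the closure of $\T$ does not contain $G$.
\end{itemize}

In the rest of this section $M$ is not a homotopy sphere, and $H$ is admissible for $M$. We prove the following theorem.

\begin{theorem}\label{nonsphere}
$H$ has a test set.
\end{theorem}

We first construct the sets $Z_1$ and $Z_2$ of Section \ref{s12}, and then the constants in (\ref{model}).

\subsection{Two sets which cannot be moved apart.}

\begin{lemma}\label{cup}
There are $k$ with $0<k\le n/2$ and cohomology classes of $M$ with local coefficients, of degrees $k$ and $n-k$, whose cup product is nonzero.
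\end{lemma}

\begin{proof}
Since $M$ is not a circle, $n\ge2$. There is a nonzero class $\beta\in H^i(M;\mathcal L)$ with $0<i<n$. If $M$ is simply connected, this holds with $\mathcal L=\Z$, since $M$ is not a homotopy sphere. Otherwise let $\mathcal L$ be the augmentation ideal of $\Z[\pi_1M]$. No invariant element of $\Z[\pi_1M]$ has augmentation $1$, so the connecting map $H^0(M;\Z)\to H^1(M;\mathcal L)$ is nonzero.

By Poincar\'e duality, $\beta\cap[M]$ is a nonzero member of $H_{n-i}(M;\mathcal L')$, where $\mathcal L'$ is $\mathcal L$ twisted by the orientation character. We have
\[
H^{n-i}(M;\mathrm{Hom}(\mathcal L',\mathbb Q/\Z))=\mathrm{Hom}(H_{n-i}(M;\mathcal L'),\mathbb Q/\Z).
\]
So some class $\alpha$ of degree $n-i$ does not vanish on $\beta\cap[M]$, and $\alpha\cup\beta\ne0$. Let $k=\min(i,n-i)$.
\end{proof}

For $\delta>0$ and $a\in\R^d$, the {\it grid} of $a$ consists of the hyperplanes $x_i\in a_i+\delta\Z$. Let $Z(a,r)$ be the set of points of $M$ which lie on at least $r$ of these hyperplanes.

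\begin{lemma}\label{meet}
If $\delta$ is small, then $Z(a,n-k)\cap v(Z(a',k))\ne\emptyset$ for all $a,a'$ and every homeomorphism $v$ of $M$.
\end{lemma}

\begin{proof}
For $x\in M- Z(a,r)$, let $d_i=(2/\delta)\operatorname{dist}(x_i,a_i+\delta\Z)\in[0,1]$, and let $d_*>0$ be the $r$-th smallest of these numbers. Move each $x_i$ away from the nearest point of $a_i+\delta\Z$ until $d_i$ becomes $\min(1,d_i/d_*)$. This motion is continuous in $x$, and it ends in the $(r-1)$-skeleton of the dual cubical complex. For small $\delta$ it takes place in a tubular neighborhood of $M$. So the inclusion of $M- Z(a,r)$ in $M$ factors up to homotopy through an $(r-1)$-dimensional complex. Hence every class of degree $r$, with any local coefficients, vanishes on $M- Z(a,r)$, and also on its image under $v$.

If the two sets in the lemma were disjoint, their complements would form an open cover of $M$. Each of the two classes of Lemma \ref{cup} would vanish on one member of the cover, and so their product would be zero.
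\end{proof}

Fix such a $\delta$. By Sard's theorem we can choose $a^0,\dots,a^{2m+1}$ such that their grids have no hyperplane in common, and such that at each $p\in M$ the equations of the hyperplanes through $p$ have independent differentials on $T_pM$. Let
\[
Z_1=\bigcup_{\nu=1}^{2m+1}Z(a^\nu,n-k),\qquad Z_2=Z(a^0,k),\qquad P=Z_1\cap Z_2 .
\]
At most $n$ hyperplanes pass through a point of $M$, and $3(n-k)>n$. So no point belongs to three of the sets $Z(a^\nu,n-k)$. By Lemma \ref{meet},
\begin{equation}\label{many}
|Z_1\cap v(Z_2)|>m\quad\text{for every }v\in H.
\end{equation}

A {\it sheet} of $Z_1$ is a nonempty intersection of $M$ with $n-k$ hyperplanes from the grid of one $a^\nu$, $\nu\ge1$. It is a compact analytic submanifold of dimension $k$, and the equations of these hyperplanes generate an ideal in the ring of analytic functions on $M$. Let $I_1$ be the product of these finitely many ideals, and let $F_1,\dots,F_q$ generate $I_1$. The common zero set of the $F_b$'s is $Z_1$. Define $I_2$ from $Z_2$ in the same way.

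Exactly $n$ hyperplanes pass through a point $p\in P$. They provide coordinates $(x',x'')\in\R^k\times\R^{n-k}$ near $p$, in which $I_1$ is generated by $x''$ and $I_2$ by $x'$. In particular, $P$ is finite.

Let $\fa$ be the set of all $X\in I_1\X$ such that every member of $\Delta(X)$ fixes $Z_1$ pointwise.

\begin{lemma}\label{good}
There is $X_*\in I_1\X$ such that for every $X\in I_1\X$ we have $X+\sigma X_*\in\fa$ for all large $\sigma$.
\end{lemma}

\begin{proof}
In each component of each sheet choose a point $z$ which lies on no other sheet. Take coordinates $(x',x'')\in\R^k\times\R^{n-k}$ centered at $z$, in which $I_1$ is generated by $x''$. Consider the field
\[
\sum_{i=1}^{n-k}(i+x_i')\,x_i''\,\frac{\partial}{\partial x_i''},\qquad\text{where }x_i'=0\text{ for }i>k .
\]
Its derivative at $z$ has rank $n-k$. Along the sheet, the nonzero eigenvalues of its derivative are $i+x_i'$, and they are simple near $z$. Since $k\le n-k$, the characteristic polynomial of the derivative, as a function on the sheet, is an immersion at $z$.

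These two properties are $C^2$ open among fields which vanish on the sheet. They imply that near $z$ the zero set is the sheet, and that all its points near $z$ are marked. Patch the local models into a smooth field $\sum F_bY_b$, and approximate the $Y_b$'s by analytic fields. We obtain $X_*\in I_1\X$ having the two properties at all the chosen points. For large $\sigma$ the field $X_*+X/\sigma$ has them too, and so does $X+\sigma X_*$. By Lemma \ref{marked}, a member of $\Delta(X+\sigma X_*)$ fixes a nonempty open subset of each component of each sheet. Being analytic, it fixes $Z_1$ pointwise.
\end{proof}

\subsection{The main construction.}

For $i=1,2$ let $A_i\le G$ be the group generated by the flows of the fields in $I_i\X$. It fixes $Z_i$ pointwise. A sequence $\ell_1,\dots,\ell_L$ is {\it alternating} if $L$ is odd, $\ell_i\in A_1$ for odd $i$, and $\ell_i\in A_2$ for even $i$. Its {\it partial products} are $c_i=\ell_1\cdots\ell_i$. They fix $P$ pointwise.

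\begin{lemma}\label{letters}
There is an alternating sequence with the following properties.

{\rm(1)} For every $p\in M$, either $c_L$ expands at $p$, or there is $1\le i<L$ such that $c_{i'}c_i^{-1}$ expands at $p$ for all $i'\ne i$ with $1\le i'<L$.

{\rm(2)} $c_L$ expands at every point of $P$.

{\rm(3)} The common zero set of the functions $F_b\circ c_i^{-1}$, $i$ odd, is $P$. Their differentials span $T_p^*M$ at every $p\in P$.
\end{lemma}

\begin{proof}
Let $\X^\infty$ be the space of smooth fields, and let $A_i^\infty$ be generated by the flows of the fields in $I_i\X^\infty$. Then $A_i$ is dense in $A_i^\infty$, and $A_i^\infty$ contains every flow supported off $Z_i$. Properties (1)--(3) are $C^1$ open. For (3) this uses the fact that the functions always vanish on $P$. So it suffices to construct an alternating sequence from $A_1^\infty$ and $A_2^\infty$.

\smallskip{\bf Step 1.} Near each $p\in P$ take the field $\sum_{i\le k}x_i'\,\partial/\partial x_i''$, and cut it off. Its time-one map $g_0\in A_2^\infty$ satisfies $T_pZ_1\cap T_p\,g_0(Z_1)=0$ for $p\in P$. Choose small disjoint closed geodesic balls $O_p$, centered at the points of $P$, such that $O_p\cap Z_1\cap g_0(Z_1)=\{p\}$.

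Let $B$ be an open coordinate box whose closure lies in a chart and is disjoint from $Z_1\cup Z_2$. Let $B',B''\subseteq B$ be disjoint closed cubes. The group $\Gamma$ generated by $A_1^\infty$ and $A_2^\infty$ has open orbits in the connected set $M-P$, so it is transitive there. Choose $g_1,\dots,g_r\in\Gamma$ such that the sets $g_j(B')$ cover $M-\bigcup_p\operatorname{int}O_p$.

Inserting identities where needed, we find an alternating sequence whose partial products of odd index include $g_0,\dots,g_r$, and whose last partial product is $\Id$. It satisfies (3), since $g_j(B')$ is disjoint from $g_j(Z_1)$. The next two steps keep these partial products, and so they preserve (3). Let $C\ge2$ bound the derivatives of all the present partial products and of their inverses.

\smallskip{\bf Step 2.} Let $\theta>0$. By Vitali's covering theorem, we can add to the $O_p$'s finitely many small closed geodesic balls, keeping all of them disjoint, so that the complement $Y$ of the union of their interiors has volume less than $\theta$. Let $X$ be a smooth field which near each ball is the gradient of the squared distance from the center. Then $\nabla X$ is positive definite on the balls. Since $X$ vanishes on $P$, we can write $X=X_1+X_2$ with $X_i\in I_i\X^\infty$.

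Append $\exp(sX_2)$ and $\exp(sX_1)$ to the sequence. For small $s>0$, the last partial product $\exp(sX_2)\exp(sX_1)$ expands at every point of the closed balls. This gives (2), and (1) for $p\notin Y$. The bound $C$ remains valid.

\smallskip{\bf Step 3.} Choose $\Lambda$ so large that a coordinate homothety of ratio $1/\Lambda$ between two cubes in $B$ has derivative of norm less than $C^{-2}$. Note that $\Lambda$, $r$ and the $g_j$'s do not depend on $\theta$.

Subdivide $B'$ into cubes of side $h$. List as $(j_\nu,R_\nu)$ all the pairs $(j,R)$ such that $1\le j\le r$ and $R$ is one of these cubes which meets the compact set $g_j^{-1}(Y)$. If first $\theta$ and then $h$ are small, the total volume of the listed cubes is as small as we wish. So we may assume that $B''$ contains pairwise disjoint closed cubes $W_\nu$ of side $\Lambda h$, one for each $\nu$.

Since $n\ge2$, there is a product $d_\nu$ of flows compactly supported in $B$ which maps $W_\nu$ onto $R_\nu$ by a homothety, and which is the identity near all the other cubes $W_{\nu'}$. To get it, shrink $W_\nu$, move it along a path which avoids the other cubes, and enlarge it to $R_\nu$. Clearly $d_\nu\in A_1^\infty\cap A_2^\infty$. For each $\nu$, insert the pair $d_\nu,d_\nu^{-1}$ after an odd position at which the partial product is $g_{j_\nu}$. The sequence is still alternating. Apart from repetitions of old ones, its only new partial products are the maps $g_{j_\nu}d_\nu$, one for each $\nu$.

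Let $p\in Y$. Then $p=g_{j_\nu}d_\nu(x)$ for some $\nu$ and some $x\in W_\nu$. Let $c_i$ be the partial product $g_{j_\nu}d_\nu$. Then $|Dc_i(x)\xi|<C^{-1}|\xi|$ for $\xi\ne0$. Every other partial product $c_{i'}$ coincides near $x$ with an old one, so $|Dc_{i'}(x)\xi|\ge C^{-1}|\xi|$. Hence $c_{i'}c_i^{-1}$ expands at $p$. This proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonsphere}]
Take the sequence of Lemma \ref{letters}, and consider the products
\begin{equation}\label{big}
f=u\ \ell_1k_1\ (v\ell_2v^{-1})\ \ell_3k_3\ (v\ell_4v^{-1})\cdots\ell_Lk_L\ u^{-1}.
\end{equation}
Moving the constants to the right, we get
\[
fc_L^{-1}=u\,(c_1k_1c_1^{-1})(c_1vc_1^{-1})(c_2v^{-1}c_2^{-1})(c_3k_3c_3^{-1})\cdots(c_Lk_Lc_L^{-1})(c_Lu^{-1}c_L^{-1}).
\]
Regard the right side as a word $w$. Its unknowns are $u$ and $v$, with trivial finite groups, and $c_ik_ic_i^{-1}$ is the factor of the second kind given by $c_{i*}\fa$. The only rival of the first factor is $c_L$. The rivals of $c_iv^{\pm1}c_i^{-1}$ are the maps $c_{i'}c_i^{-1}$ with $i'\ne i$ and $1\le i'<L$. So by \ref{letters}(1), $w$ is expanding.

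We check that $w$ is spanning. By \ref{letters}(2), the map $\Id-Dc_L(p)$ is invertible for every $p\in P$. So there are finitely many fields of the form $\alpha-c_{L*}\alpha$ whose values on $P$ span $\bigoplus_{p\in P}T_pM$. Choose $\rho$ so small that these are $\rho$-variations, that every $c_{i*}X_*$ belongs to $\X(\rho)$, and that the functions in \ref{letters}(3) extend to $D(\rho)$ and have no common zeros there other than $P$. It remains to show that every $E\in\X(\rho)$ which vanishes on $P$ is a linear combination of $\rho$-variations.

By \ref{letters}(3), the functions $F_b\circ c_i^{-1}$ generate the ideal sheaf of $P$ on the Stein manifold $D(\rho)$. Apply Cartan's Theorem B to the components of $E$, then apply $\Pi$ and take real parts. We obtain
\[
E=\sum_{i\text{ odd}}\ \sum_b(F_b\circ c_i^{-1})\,E_{b,i},\qquad E_{b,i}\in\X(\rho).
\]
Each term belongs to $c_{i*}(I_1\X)\cap\X(\rho)$. By Lemma \ref{good}, it is the difference of two members of $c_{i*}\fa\cap\X(\rho)$. So $w$ is spanning.

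Choose a countable $\fa_0\subseteq\fa$ for which $w$ is still spanning. Let $\T$ be the set of all products (\ref{big}) in which $u,v\in H$ and the $k_i$'s belong to the group generated by $\bigcup_{X\in\fa_0}\Delta(X)$. Then $\T$ is existential. It contains $\mathrm{Val}(w)c_L$, so by Theorem \ref{solve} it is an $\omega$-neighborhood of $c_L$. The product (\ref{big}) fixes every point of $u(Z_1\cap v(Z_2))$. By (\ref{many}) and $(**)$, $\T$ is a test set.
\end{proof}

\section{Homotopy spheres}\label{s5}

\subsection{Test sets from periodic diffeomorphisms.}

We write $[x,b]=xbx^{-1}b^{-1}$. As before, $H$ is admissible for $M$.

\begin{prop}\label{symm}
Suppose that $n\ge2$, that $Q\le G$ is finite, and that more than $m(M)$ points of $M$ have a nontrivial stabilizer in $Q$. Then $H$ has a test set.
\end{prop}

\begin{proof}
Let $F$ be the set of points with nontrivial stabilizer, and choose $P\subseteq F$ with $m+1$ points. Each of $F$ and $P$ is the zero set of a nonzero analytic function. If $Z$ is such a set, then a smooth flow supported off $Z$ can be approximated by analytic flows which fix $Z$ pointwise. Indeed, one divides the field by the function, approximates, and multiplies back.

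Let $p\in M-P$, and take $p_0\notin F$. Compose a strong contraction at $p_0$, supported in a small ball, with a fixed diffeomorphism which takes $p_0$ to $p$ and is a product of flows supported off $P$. After approximation, we obtain $g\in G$ such that $g$ fixes $P$ pointwise, $p\notin g(F)$, and $gqg^{-1}$ expands at $p$ for all $q\in Q-\{\Id\}$. The orbit of $p$ under $gQg^{-1}$ is disjoint from $g(F)$. So there is $b\in G$ which fixes $g(F)$ pointwise and expands at every point of this orbit.

Let the unknown $x$ range over the centralizer of $gQg^{-1}$. The rivals of the first factor of $[x,b]=x\,(bx^{-1}b^{-1})$ are the maps $q'\ne\Id$ and $bq'$, where $q'\in gQg^{-1}$. They all expand at $p$, and hence near $p$. Moreover, every $x\in H$ which commutes with $gQg^{-1}$ preserves $g(F)$. So $[x,b]$ fixes $g(F)\supseteq P$ pointwise.

Choose $X_*\in\X$ which vanishes on $P$ and has derivative $\Id$ there, and let $c=\exp X_*$. Then $c$ expands near $P$. By compactness, finitely many of the above commutators $[x_j,b_j]$ serve for all the points at which $c$ does not expand. Let $\fa$ be the set of fields having a nondegenerate zero at each point of $P$. Consider
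\begin{equation}\label{sph}
f=u\,[x_1,b_1]\cdots[x_r,b_r]\,k\,c\,u^{-1}.
\end{equation}
Then $fc^{-1}$ is an expanding word $w$, whose last factor is $cu^{-1}c^{-1}$, and in which $k$ is the factor of the second kind given by $\fa$. It is spanning for small $\rho$. Indeed, the variations $\alpha-c_*\alpha$ take all values on $P$, and a field $E$ which vanishes on $P$ is the difference of the members $E+\sigma X_*$ and $\sigma X_*$ of $\fa$, for large $\sigma$.

Choose a countable $\fa_0\subseteq\fa$ for which $w$ is spanning. Let $\T$ be the set of products (\ref{sph}) in which $u\in H$, each $x_j\in H$ commutes with its finite group, and $k$ belongs to the group generated by $\bigcup_{X\in\fa_0}\Delta(X)$. Then $\T$ is existential, and by Theorem \ref{solve} it is an $\omega$-neighborhood of $c$. By Lemma \ref{marked}, the product (\ref{sph}) fixes $u(P)$ pointwise. So by $(**)$, $\T$ is a test set.
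\end{proof}

\begin{cor}\label{spheres}
If $M$ is a homotopy sphere of dimension $n\ge2$ and is not an exotic $4$-sphere, then $H$ has a test set.
\end{cor}

\begin{proof}
{\bf Case 1.} $M$ is diffeomorphic to $S^n$. Then it is analytically diffeomorphic to $S^n$, and $m=2$. Let $Q$ be the group of diagonal matrices in $SO(3)\le SO(n+1)$. At least six points have a nontrivial stabilizer, so Proposition \ref{symm} applies.

{\bf Case 2.} $M$ is not diffeomorphic to $S^n$. By Perelman's theorem \cite{MT} and by \cite{KM,Sm}, $n\ge7$. The oriented homotopy $n$-spheres, up to diffeomorphism, form a finite group $\Theta_n$ under connected sum \cite{KM,Sm}. The complement of an open disk in $M$ is a disk \cite{Sm}. So the group $\pi_0\Diff^+(M)$ of isotopy classes of orientation preserving diffeomorphisms is a quotient of $\pi_0\Diff(D^n,\partial D^n)$. The latter is isomorphic to $\Theta_{n+1}$ by \cite{Ce}, and is therefore finite.

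Choose a prime $r$ which divides the order of neither $\Theta_n$ nor $\pi_0\Diff^+(M)$. Then $M$ is the connected sum of $r$ copies of some $\Sigma\in\Theta_n$. Take a rotation of $S^n$ of order $r$ with fixed set $S^{n-2}$, and attach a copy of $\Sigma$ equivariantly at each point of a free orbit. This standard construction gives an orientation preserving diffeomorphism of $M$ of order $r$ with infinitely many fixed points.

A smooth action of a finite group is analytic for some compatible analytic structure \cite{Il}, and that structure is analytically diffeomorphic to the given one. So we may take our diffeomorphism to be analytic. By the choice of $r$ it belongs to $G$. Proposition \ref{symm} applies.
\end{proof}

\subsection{The circle.}

\begin{prop}\label{circle}
If $M=\R/\Z$, then $H$ has a test set.
\end{prop}

\begin{proof}
Embed $M$ as a round circle. Call a finite set {\it fine} if its complementary arcs are shorter than $1/100$.

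Let $g=\exp(-s\sin(2\pi x)\,\partial_x)$ with small $s>0$, and let $Q$ be the conjugate by $g$ of the rotation group of order $200$. Since $g'(0)<g'(j/200)$ for $0<j<200$, every $q\in Q-\{\Id\}$ expands at $0$. All orbits of $Q$ are fine. The map $b=g\exp(\sin(400\pi x)\,\partial_x)g^{-1}$ fixes each point of the orbit of $0$ and expands there. So all the maps $q\ne\Id$ and $bq$, where $q\in Q$, expand on an open arc $J$ containing $0$.

Choose $c\in G$ which expands off $J$ and moves points by less than $1/100$. Let $P_1$ and $P_2$ be disjoint fine sets, and let $\fa_i$ be the set of fields having a nondegenerate zero at each point of $P_i$. Consider
\[
f=u\,[x,b]\,k_1k_2\,c\,u^{-1},
\]
where $x$ commutes with $Q$ and $k_i$ is the factor of the second kind given by $\fa_i$. The word $fc^{-1}$ is expanding. It is spanning, since every field is the sum of a field vanishing on $P_1$ and a field vanishing on $P_2$, and each of these is a difference as in Proposition \ref{symm}. Define $\T$ as in that proposition. It is an existential $\omega$-neighborhood of $c$.

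Each of the maps $xbx^{-1}$, $b^{-1}$, $k_1$ and $k_2$ fixes a fine set pointwise. So $[x,b]k_1k_2c$ has a lift to $\R$ which moves points by less than $1/20$. Hence the rotation number of every $f\in\T$ is within $1/20$ of $0$, and the rotation by $1/2$ is not in the closure of $\T$.
\end{proof}

\subsection{Final results.}

\begin{proof}[Proof of Theorem \ref{main}]
Replacing $\varphi$ by $\varphi^{-1}$ if necessary, we may assume that $M$ is not an exotic $4$-sphere. By Theorem \ref{nonsphere}, Corollary \ref{spheres} or Proposition \ref{circle}, $H$ has a test set. Apply Theorem \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{inner}]
Part (a) is the case $M=N$ of Theorem \ref{main}. In Part (b), the only case not covered by Theorem \ref{main} is that of two homotopy $4$-spheres. These are homeomorphic by Freedman's theorem \cite{Fr}.
\end{proof}

\begin{thebibliography}{KKN}\small

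\bibitem[Ba]{Ba} A. Banyaga, {\it The structure of classical diffeomorphism groups}, Kluwer, 1997.

\bibitem[Ce]{Ce} J. Cerf, La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie, Publ. Math. IH\'ES 39 (1970), 5--173.

\bibitem[CM]{CM} L. Chen and K. Mann, Structure theorems for actions of homeomorphism groups, arXiv:1902.05117.

\bibitem[De]{De} J.-P. Demailly, {\it Complex analytic and differential geometry}, Institut Fourier, 2012.

\bibitem[Fi]{Fi} R. P. Filipkiewicz, Isomorphisms between diffeomorphism groups, Ergodic Theory Dynam. Systems 2 (1982), 159--171.

\bibitem[Fo]{Fo} F. Forstneri\v c, Noncritical holomorphic functions on Stein manifolds, Acta Math. 191 (2003), 143--189.

\bibitem[Fr]{Fr} M. H. Freedman, The topology of four-dimensional manifolds, J. Differential Geom. 17 (1982), 357--453.

\bibitem[GR]{GR} V. Gol'dshtein and M. Rubin, Reconstruction of domains from their groups of quasiconformal autohomeomorphisms, Differential Geom. Appl. 5 (1995), 205--218.

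\bibitem[Gr]{Gr} J. Grabowski, Isomorphisms and ideals of the Lie algebras of vector fields, Invent. Math. 50 (1978), 13--33.

\bibitem[He]{He} M. R. Herman, Sur le groupe des diff\'eomorphismes $\R$-analytiques du tore, Lecture Notes in Math. 484, Springer, 1975, 36--42.

\bibitem[Ho]{Ho} L. H\"ormander, {\it An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem[Il]{Il} S. Illman, Every proper smooth action of a Lie group is equivalent to a real analytic action: a contribution to Hilbert's fifth problem, Ann. of Math. Stud. 138 (1995), 189--220.

\bibitem[Ka]{Ka} R. R. Kallman, Uniqueness results for homeomorphism groups, Trans. Amer. Math. Soc. 295 (1986), 389--396.

\bibitem[Ke]{Ke} A. S. Kechris, {\it Classical descriptive set theory}, Springer, 1995.

\bibitem[KM]{KM} M. Kervaire and J. Milnor, Groups of homotopy spheres I, Ann. of Math. 77 (1963), 504--537.

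\bibitem[KKN]{KKN} S.-h. Kim, T. Koberda and J. de la Nuez Gonz\'alez, Elementary equivalence and diffeomorphism groups of smooth manifolds, arXiv:2507.07427.

\bibitem[MW]{MW} K. Mann and M. Wolff, Reconstructing maps out of groups, arXiv:1907.03024.

\bibitem[Ma]{Ma} J. N. Mather, Commutators of diffeomorphisms, Comment. Math. Helv. 49 (1974), 512--528.

\bibitem[MT]{MT} J. Morgan and G. Tian, {\it Ricci flow and the Poincar\'e conjecture}, Amer. Math. Soc., 2007.

\bibitem[Mo]{Mo} C. B. Morrey, The analytic embedding of abstract real-analytic manifolds, Ann. of Math. 68 (1958), 159--201.

\bibitem[Ru]{Ru} M. Rubin, On the reconstruction of topological spaces from their groups of homeomorphisms, Trans. Amer. Math. Soc. 312 (1989), 487--538.

\bibitem[RY]{RY} M. Rubin and Y. Yomdin, Reconstruction of manifolds and subsets of normed spaces from subgroups of their homeomorphism groups, Dissertationes Math. 435 (2005); arXiv:math/0510118.

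\bibitem[Ry]{Ry} T. Rybicki, Isomorphisms between groups of diffeomorphisms, Proc. Amer. Math. Soc. 123 (1995), 303--310.

\bibitem[Sm]{Sm} S. Smale, On the structure of manifolds, Amer. J. Math. 84 (1962), 387--399.

\bibitem[Ta]{Ta} F. Takens, Characterization of a differentiable structure by its group of diffeomorphisms, Bol. Soc. Brasil. Mat. 10 (1979), 17--25.

\bibitem[Th]{Th} W. Thurston, Foliations and groups of diffeomorphisms, Bull. Amer. Math. Soc. 80 (1974), 304--307.

\bibitem[Ts]{Ts} T. Tsuboi, On the group of real analytic diffeomorphisms, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 42 (2009), 601--651.

\bibitem[W]{W} J. V. Whittaker, On isomorphic groups and homeomorphic spaces, Ann. of Math. 78 (1963), 74--91.

\end{thebibliography}
\end{document}
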